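# Effective quantifier elimination in free groups by halving a shortest witness

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a free group of finite rank at least 2. Formulas may contain elements of $F$ as constants. We give a new proof of the main theorem of Kharlampovich and Myasnikov [KM12].

**Theorem 1.** There is an algorithm which, given a first-order formula, finds a Boolean combination of $\exists\forall$-formulas defining the same set over $F$.

**Previous work.** The existence of such a Boolean combination is due to Sela [S06] and to Kharlampovich–Myasnikov [KM06]. Sela's proof is not effective. The algorithm of [KM06, KM12], extended to torsion-free hyperbolic groups in [KM13], makes each stage of the elimination procedure effective. It needs effective JSJ decompositions, Makanin–Razborov diagrams, induced and tight enveloping NTQ systems, bounds on algebraic solutions, and two iterative procedures with delicate termination proofs.

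Theorem 1 also follows from existence together with the decidability of $\mathrm{Th}(F)$. But the only earlier proof of decidability I know goes through that same effective procedure, and Sela has disputed it [S14].

**What is new.** We prove decidability directly, with none of this machinery. For a model $N$ of Peano arithmetic (PA), let $F^N$ be the group of reduced words in the sense of $N$; see [NFG] on such groups. Statements about $F^N$ translate effectively into statements about $N$. Let $\Theta$ consist of PA and the translations of the universal sentences true in $F$. By Makanin's theorem [Ma], this is a decidable set of axioms.

**Theorem 2.** For every model $N$ of $\Theta$, the inclusion $F\le F^N$ is elementary. Hence a sentence is true in $F$ if and only if $\Theta$ proves its translation, and $\mathrm{Th}(F)$ is decidable.

The second assertion follows from the first by Gödel's completeness theorem, since $\Theta$ holds in the standard integers.

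*Proof of Theorem 1.* Given $\varphi(x)$, search for a Boolean combination $\theta(x)$ of $\exists\forall$-formulas together with a $\Theta$-proof of the translation of $\forall x(\varphi\leftrightarrow\theta)$. Any output is correct. An equivalent $\theta$ exists by [S06], without constants if $\varphi$ has none. So the search halts, by Theorem 2. ∎

Sela's non-effective existence theorem, which [KM12] also takes as known, is not reproved here. It is used only to see that this search halts. The proof of Theorem 2 uses nothing from [S06], [KM06] or [KM12]. (For rank at most 1, Theorem 1 is classical. Infinite rank reduces to finite rank, since non-abelian free factors are elementary [S06].)

The idea is that a witness much longer than the parameters can be replaced by one of half the length. Arithmetic induction supplies a shortest witness, and this replaces the termination arguments. The method is inspired by the shortening argument of Rips and Sela. Lemma 7 uses words of the kind introduced by Merzlyakov, and Lemma 4 uses the polynomial-growth argument familiar from the work of Levitt and Gaboriau on systems of isometries.

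## 2. Results used

Trees are real trees, and arcs are non-degenerate. Stabilizers of arcs and tripods are pointwise. We use the following terms.

- A *morphism* of trees is a map such that each arc has a finite subdivision on whose parts the map is isometric.
- A $V$-tree is *indecomposable* if, for any arcs $I,J$, there are translates $v_1I,\dots,v_nI$ covering $J$, with consecutive ones sharing an arc. Such a tree is minimal and has dense orbits.
- A *transverse covering* is an invariant family of closed subtrees, called *components*, such that two components share at most one point and each arc is covered by finitely many. An indecomposable subtree lies in one component [G, §1].
- A *surface tree* $(Y,\Sigma)$ is the tree dual to an arational measured lamination on a compact surface with $\chi<0$ and fundamental group $\Sigma$.
- A countable group acting on a tree is *relatively one-ended* if, relative to some finite family of elliptic subgroups, it is finitely generated and freely indecomposable.

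A surface tree is indecomposable and is not a line. Its non-trivial point stabilizers are the boundary subgroups, and $\Sigma$ is freely indecomposable relative to them. An embedding of such surface groups sending boundary subgroups into boundary subgroups has image of finite index.

**(L)** Finitely generated subgroups of models of the universal theory of $F$ are limit groups, and so are finitely presented [R, KM98, S01].

**(T1)** [G, Theorem 5.1]. Let a torsion-free, relatively one-ended group act minimally on a non-degenerate tree. Assume that tripod stabilizers are trivial, and that an arc with non-trivial stabilizer has the same stabilizer as its subarcs. Then the tree is transversely covered by arcs with non-trivial stabilizer, lines with dense orbits, and surface trees.

**(T2)** [LP; G, Proposition 1.25]. Let a finitely presented group $H$ act minimally on a tree $Z$, let $o\in Z$, and let $S\subset H$ be finite. There is a pointed $H$-tree $(T,\tilde o)$ with an equivariant morphism $\pi:(T,\tilde o)\to(Z,o)$ such that $d(\tilde o,h\tilde o)=d(o,ho)$ for $h\in S$. It is transversely covered by arcs and by trees that are indecomposable under their stabilizers. There are finitely many orbits of components, and of pairs consisting of a component and a point where it meets another.

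**(T3)** [H, Theorem 5.3]. Let a countable group $V=V_1*\dots*V_k*F_n$ act minimally on $Y$, with trivial arc stabilizers and each $V_i$ elliptic. There are minimal simplicial $V$-trees $Y_j$, with trivial edge stabilizers and each $V_i$ elliptic, whose translation lengths converge to those of $Y$ and which admit equivariant 1-Lipschitz maps to $Y$.

**(T4)** [P]. For minimal irreducible $V$-trees, convergence $Y_j\to Y$ of translation lengths implies equivariant Gromov convergence. Thus finitely many points $y\in Y$ have approximations $y_j\in Y_j$ with $d(y_j,vy'_j)\to d(y,vy')$ for all $v\in V$.

**(T5)** [EGPS, Theorem 1.4], due to Lindenstrauss and Mirzakhani for orientable surfaces. The closure of the mapping class group orbit of an arational measured lamination $\mu$ contains $t\mu$ for every $t>0$. (The surfaces excluded there carry no arational lamination.)

## 3. Reduction to halving

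Passing to an elementary extension, we may assume that $N$ is $\mathfrak c^+$-saturated, where $\mathfrak c=2^{\aleph_0}$. So any finitely satisfiable family of at most $\mathfrak c$ first-order conditions has a solution.

Put $M=F^N$, with word length $|\cdot|$ taking values in $N$. The elementary facts about reduced words, axes, roots and centralizers are provable in PA, so they hold in $M$. For $s\ge1$ in $N$ define
$$G_s=\{g\in M:\ |g|\le ns\text{ for some standard }n\}.$$
For $g\in G_s$ let $\ell_s(g)\in\mathbb R$ be the standard part of $|g|/s$. Let $B_s$ be the subgroup where $\ell_s=0$.

**Halving Theorem.** Let $s$ be nonstandard. For every $z\in G_s$ there is $z'\in G_s$ with $\ell_s(z')=\ell_s(z)/2$ that satisfies, in the group $G_s$, the same formulas with parameters in $B_s$ as $z$.

*Proof of Theorem 2 from the Halving Theorem.* We show $G_s\prec M$ for all $s$ simultaneously, by induction on formulas. This suffices because $G_1=F$. Only the existential step needs an argument.

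Suppose $a$ is a tuple in $G_s$ and $M\models\exists y\,\varphi(a,y)$. By induction in $N$ there is a shortest witness $z$. If $z\in G_s$, the induction hypothesis gives $G_s\models\varphi(a,z)$, as required.

Otherwise $t=|z|$ is nonstandard and $a$ lies in $B_t$. By the induction hypothesis, $G_t\models\varphi(a,z)$. Halving gives $z'$ with $|z'|<t$ and $G_t\models\varphi(a,z')$. By the induction hypothesis again, $M\models\varphi(a,z')$. This contradicts the choice of $z$. ∎

From now on fix a nonstandard $s$ and write $G,B,\ell$. An integer $n$ of $N$ is *negligible* if $n/s$ is infinitesimal.

## 4. The tree at scale $s$

The set $X=G/B$, with $d(gB,hB)=\ell(g^{-1}h)$, is a real tree: it is the Cayley tree of $M$ seen at scale $s$. The group $G$ acts transitively, and $B$ is the stabilizer of the base point $o$. Roots of elements of $G$ lie in $G$, and elements of $G$ that are conjugate in $M$ are conjugate in $G$.

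**Lemma 1.**

(a) The fixed set of a non-trivial elliptic element is a line, which we call *periodic*. Periodic lines sharing an arc coincide. The centralizer of the element is abelian, acts transitively on the line by translations, and contains every element carrying an arc of the line into the line.

(b) Suppose the arc $[x,y]$ lies in no periodic line, and let $x',y'\in X$. For all small $\eta>0$, at most one $g\in G$ satisfies $d(gx,x')\le\eta$ and $d(gy,y')\le\eta$. This $g$ satisfies $gx=x'$ and $gy=y'$.

*Proof.* (a) We may take the element $b$ in $B$. Its fixed set is the image of its axis in the Cayley tree. Its centralizer consists of the powers $u^n\in G$ of its primitive root $u$, whose translation length is negligible. If two axes overlap in more than the sum of the translation lengths, the elements commute and the axes coincide. This gives the remaining assertions.

(b) If there were two such elements for every $\eta$, saturation would give two for $\eta=0$. Their quotient would fix $[x,y]$, which is impossible. So there is at most one for small $\eta$. Now decrease $\eta$ if necessary. ∎

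By (b), a line on which a subgroup has dense orbits is periodic. Call periodic lines, and surface trees $(Y,\Sigma)$ with $Y\subset X$ and $\Sigma\le G$, *pieces*. The group of a periodic line is the centralizer in (a). All pieces are indecomposable. By (T1):

> **(∗)** If a non-elliptic subgroup of $G$ is relatively one-ended, its minimal subtree is transversely covered by surface trees and by subtrees of periodic lines.

Call a subgroup $A$ with $B\le A\le G$ *convex* if $X_A=Ao$ is a subtree. The translates of $X_A$ partition $X$, and we call them *$A$-cosets*. The definition of indecomposability gives:

> **(∗∗)** Let an indecomposable $V$-tree, with $V\le G$, map equivariantly to $X$. If one arc maps into an $A$-coset, then the whole tree maps into that coset.

Let $\lambda\in\{\frac12,2\}$. A *$\lambda$-map* on a convex group $A$ is a homomorphism $f:A\to G$ that is the identity on $B$ and satisfies $\ell\circ f=\lambda\ell$. It is injective and induces a homothety $X_A\to X$. So $f(A)$ is convex, and $f^{-1}$ is a $\lambda^{-1}$-map.

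For a subtree $Y\ni o$, choose *frames* $g_y\in G$ with $g_yo=y$ and $g_o=1$. Put
$$w_{xy}=g_x^{-1}g_y,\qquad P_Y=\langle B,\ g_y\ (y\in Y)\rangle .$$
The group $P_Y$ does not depend on the frames. Call it *small* if $|Y|\le\mathfrak c$. The image of a small group under a $\lambda$-map is small.

**Lemma 2.**

(a) Every $g\in P_Y$ is a product $b_0w_1b_1\cdots w_nb_n$, with $b_i\in B$, each $w_i$ some $w_{xy}$, and $\sum\ell(w_i)=\ell(g)$. Hence $P_Y$ is convex, and each arc of $X_{P_Y}$ contains a translate of an arc of $Y$.

(b) Over $B$, the group $P_Y$ is presented by the generators $g_y$, the relation $g_o=1$, and those relations
$$b\,w_{xy}\,b'=w_{zt}\qquad(b,b'\in B)\tag{R}$$
that hold in $G$.

*Proof.* Write an element of the presented group as $b_0w_1\cdots w_nb_n$ with all $\ell(w_i)>0$. This word traces a path in $X$ made of $n$ translates of arcs of $Y$.

Suppose the path backtracks at $w_ib_iw_{i+1}$. Cut both arcs where their overlap ends, writing $w_i=pq$ and $w_{i+1}=q'p'$ with all four factors of the form $w_{xy}$. Then $qb_iq'=b$ for some $b\in B$, and this is a relation (R). Replace $w_ib_iw_{i+1}$ by $pbp'$. Either $n$ drops, or one backtracking junction disappears and none is created.

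So we reach a word tracing a geodesic, which proves (a). If the element is trivial in $G$, this word has $n=0$, which proves (b). ∎

We use Lemma 2 as follows. Let $g'_y\in G$, with $g'_o=1$, and put $w'_{xy}=g_x'^{-1}g'_y$. If the $w'_{xy}$ satisfy all relations (R) of the $w_{xy}$, then $g_y\mapsto g'_y$ defines a homomorphism fixing $B$. By (a), any bound $\ell(w'_{xy})\le K\ell(w_{xy})$ extends to all of $P_Y$. Applying this in both directions gives:

> **Criterion.** If $\ell(w'_{xy})=\lambda\ell(w_{xy})$ for all $x,y$, and the two families satisfy the same relations (R), then $g_y\mapsto g'_y$ defines a $\lambda$-map.

**Lemma 3.** If $A$ and $P$ are convex and $A\cap P=B$, then $\langle A,P\rangle=A*_BP$. This group is convex, and $\ell$ is additive on reduced products.

*Proof.* Since $X_A\cap X_P=\{o\}$, a reduced product traces a geodesic. ∎

Our aim is to extend any $\lambda$-map on a small group to one more element. We first extend over pieces, then over what remains.

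## 5. Extending over a piece

A piece $(Y,\Sigma)$ is *full* if $\Sigma$ contains every $g\in G$ for which $gY\cap Y$ contains an arc. Periodic lines are full.

**Lemma 4.** A surface tree $(Y,\Sigma)$ that is not full lies in a surface tree $(Y^+,\Sigma^+)$ with $1<[\Sigma^+:\Sigma]<\infty$. Since $|\chi|$ decreases, every piece lies in a full piece.

*Proof.* The tree $Y$ shares no arc with a periodic line, since otherwise indecomposability and Lemma 1(a) would make it a line. Choose $\gamma\notin\Sigma$ and an arc $J\subset Y$ with $\gamma J\subset Y$. Put $\Sigma^+=\langle\Sigma,\gamma\rangle$.

Suppose $\Sigma^+$ splits freely relative to the boundary subgroups of $\Sigma$. In the Bass–Serre tree, $\Sigma$ fixes a vertex $v$ and $\gamma$ does not. Let $e_\pm$ be the first edge of $[v,\gamma^{\pm1}v]$. At most one $\sigma\in\Sigma$ has $\sigma e_+=e_-$; call the others *allowed*. A product $\sigma_1\gamma\cdots\sigma_n\gamma$ with allowed $\sigma_i$ traces a geodesic, and so determines $\sigma_1,\dots,\sigma_n$.

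Cover $\gamma J$ by finitely many $\Sigma$-translates of each of three disjoint subarcs of $J$. This gives a finite set of allowed $\sigma$ such that, for every $x\in J$, at least two of them satisfy $\sigma\gamma x\in J$. So at least $2^n$ distinct products of length $n$ carry $x$ step by step within $J$.

Each step is one of finitely many maps $t\mapsto\pm t+c$. Hence the images of $x$ take only polynomially many values, and $x$ has non-trivial stabilizer in $\Sigma^+$. This holds for all $x\in J$, and $\Sigma^+$ is countable, so some non-trivial element fixes two points of $J$. Then $Y$ shares an arc with a periodic line, a contradiction.

So (∗) applies to $\Sigma^+$. The component containing $Y$ is preserved by $\Sigma$ and $\gamma$, so it is the whole minimal subtree $Y^+$. It must be a surface tree. Boundary subgroups of $\Sigma$ are elliptic, hence peripheral in $\Sigma^+$. Thus the index is finite. ∎

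**Lemma 5.** Let $(Y,\Sigma)$ and $(Y',\Sigma')$ be full pieces through $o$. Let $\kappa:\Sigma\to\Sigma'$ be an isomorphism, and let $y\mapsto y'$ be a $\kappa$-equivariant homothety of $Y$ onto $Y'$, of ratio $\lambda$ and fixing $o$. Suppose that for each $y$ there is $h_y\in G$ with $h_yy=y'$ and $\kappa(\sigma)=h_y\sigma h_y^{-1}$ for all $\sigma\in\Sigma$ fixing $y$. Then there is a $\lambda$-map of $P_Y$ onto $P_{Y'}$.

*Proof.* Choosing $h_y$ on orbit representatives, we can arrange that $h_{\sigma y}=\kappa(\sigma)h_y\sigma^{-1}$. Put $g'_y=h_o^{-1}h_yg_y$. A relation (R) with $x\ne y$ says that
$$g_zbg_x^{-1}=g_tb'^{-1}g_y^{-1}.$$
This element $\sigma$ carries $[x,y]$ to $[z,t]$, so it lies in $\Sigma$. The equality $h_z\sigma h_x^{-1}=\kappa(\sigma)=h_t\sigma h_y^{-1}$ is then the corresponding relation for the $g'_y$. The converse is symmetric, and the case $x=y$ is trivial. Apply the Criterion. ∎

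**Lemma 6.** Let $f$ be a $\lambda$-map on a small group $A$, and let $(Y,\Sigma)$ be a full piece through $o$. Then $f$ extends to a $\lambda$-map on $\langle A,P_Y\rangle$.

*Proof.* By Lemma 2(a) and (∗∗), either $Y\subset X_A$ or $A\cap P_Y=B$. Assume the latter, and put $A'=f(A)$. It suffices to find data as in Lemma 5 with $Y'\not\subset X_{A'}$. For then $A'\cap P_{Y'}=B$, and the two $\lambda$-maps combine by Lemma 3.

*Lines.* Let $Y$ be the fixed line of $b\in B$, and let $u$ be the primitive root of $b$. By saturation there is $m>0$ in $N$, divisible by every standard positive integer, with $u^m\in B$. Every element of $\Sigma$ is some $u^{mk}$ times an element of $B$. So the divisible subgroup of $\Sigma$, a $\mathbb Q$-vector space, maps onto $\Sigma/(\Sigma\cap B)=\mathbb R$. A linear section gives $\Sigma=(\Sigma\cap B)\oplus\mathbb R$.

Take $Y'=Y$, $\kappa=\mathrm{id}\oplus\lambda$, and $h_y\in\Sigma$. Since $b$ fixes no arc of $X_A$, it fixes no arc of $X_{A'}$. Hence $Y'\not\subset X_{A'}$.

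*Surfaces.* Write $A'=P_Z$ with $|Z|\le\mathfrak c$. Consider the arcs of $Z$ that lie in no periodic line, and let $Q$ be generated by the elements carrying such an arc into $Z$. By Lemma 1(b), $|Q|\le\mathfrak c$. Fix a hyperbolic $\sigma_0\in\Sigma$. We seek a homomorphism $\kappa:\Sigma\to G$ such that:

1. $\ell\circ\kappa=\lambda\ell$;
2. $\kappa(c)$ is conjugate to $c$ for each boundary element $c$;
3. if a hyperbolic $\sigma$ is not an $n$-th power in $\Sigma$, then $\kappa(\sigma)$ is not an $n$-th power in $M$;
4. $\kappa(\sigma_0)$ is not conjugate to any element of $Q$.

These amount to at most $\mathfrak c$ first-order conditions in $N$, with 1 expressed by inequalities. So it suffices to satisfy finitely many of them.

Let $\mu$ be the lamination. The mapping classes fixing the conjugacy class of each boundary element form a normal subgroup of some finite index $d$. Given $t>0$, (T5) provides $\beta_j$ with $\beta_j\mu\to t^{1/d}\mu$, and we may take them all in one coset. Products of $d$ of the $\beta_j$ lie in the subgroup, and by continuity they carry $\mu$ arbitrarily close to $t\mu$.

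Thus there are automorphisms $\alpha_j$ of $\Sigma$, fixing the boundary classes, whose translation lengths satisfy $\|\alpha_j\sigma\|\to t\|\sigma\|$. By (T4) and transitivity, after conjugating in $G$ we have $\ell(\alpha_j\sigma)\to t\ell(\sigma)$.

These maps satisfy 2. They satisfy 3, because a root of a hyperbolic element of $\Sigma$ preserves its axis and so lies in $\Sigma$ by fullness. Choose $t$ close to $\lambda$, with $t\|\sigma_0\|$ different from the translation lengths of the finitely many given elements of $Q$. For large $j$, the given instances of 1 and 4 hold too. So $\kappa$ exists.

By 1, $\kappa$ is injective, and $\sigma o\mapsto\kappa(\sigma)o$ extends to a homothety of $Y$ onto a surface tree $Y'$ with group $\Sigma'=\kappa(\Sigma)$. Three things remain to check.

- *$Y'$ is full.* Otherwise Lemma 4 gives a hyperbolic $\gamma\notin\Sigma'$ with a power in $\Sigma'$, since the larger surface group is generated by hyperbolic elements. This contradicts 3 and uniqueness of roots.
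- *The $h_y$ exist.* If $y$ has trivial stabilizer, use transitivity. If its stabilizer is $\langle c\rangle$, use 2 to get $h\in G$ with $hch^{-1}=\kappa(c)$. Both $hy$ and $y'$ lie on the fixed line of $\kappa(c)$. Correct $h$ by an element of the centralizer of $\kappa(c)$.
- *$Y'\not\subset X_{A'}$.* Otherwise some arc $J\subset Y'$ has a translate in $Z$. By indecomposability, $\Sigma'$ is generated by the $\sigma$ for which $\sigma J\cap J$ is an arc. So $\Sigma'$ is conjugate into $Q$, contrary to 4. ∎

## 6. Extending when there are no new pieces

In this section $A\le A_1$ are small convex groups, $f$ is a $\lambda$-map on $A$, and $A'=f(A)$. We assume $A_1\neq A$ and:

> **(†)** Every piece sharing an arc with $X_{A_1}$ lies in an $A$-coset.

**Lemma 7.** Let $p_1,\dots,p_m\in G$, and let $r_i\ge\ell(p_i)$ be positive reals. There are a convex group $A''\ge A'$, elements $u_i\in A''$ with $\ell(u_i)=\lambda r_i$, and a homomorphism $\psi:A''\to G$ such that
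$$\psi|_{A'}=f^{-1},\qquad\psi(u_i)=p_i,\qquad\ell\circ\psi\le\ell/\lambda .$$

*Proof.* Let $a_1,a_2$ be basis letters and $q=\lfloor s^{2/3}\rfloor$. For $1\le j\le s^{1/4}$ in $N$, put
$$v_j=\prod_{k=1}^{q}a_1a_2^{\,jq+k}.$$
The exponents are negligible and $|v_j|/s$ is infinite. A subword of non-negligible length contains a block $a_1a_2^na_1$, so it occurs only once among all the $v_j^{\pm1}$. Thus the prefixes of $v_j$ define a ray $R_j$ from $o$, and if $g$ carries an arc of $R_j$ into $R_k$, then $j=k$ and $g=1$.

Write $A'=P_Z$ with $|Z|\le\mathfrak c$. Each arc of $Z$ has a translate in at most one ray, and by saturation there are more than $\mathfrak c$ rays. Choose $m$ rays containing no such translate. Let $u_i$ be a prefix along the $i$-th with $\ell(u_i)=\lambda r_i$, and let $Y=\bigcup[o,u_io]$. Then $P_Y\cap A'=B$, by Lemma 2(a).

Choose frames on $Y$ that include the $u_i$. They satisfy only trivial relations (R), so they may be sent anywhere. Send the frames along $[o,u_io]$ to elements whose orbit points run at constant speed along $[o,p_io]$, with $u_i\mapsto p_i$. The speed is at most $1/\lambda$. By Lemmas 2 and 3, this map and $f^{-1}$ define $\psi$ on $A''=A'*_BP_Y$. ∎

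**Lemma 8.** Let $S\subset A_1$ be finite, $H=\langle S\rangle$ and $\delta>0$. There are a convex group $A''\ge A'$ and homomorphisms $\phi:H\to A''$ and $\psi:A''\to G$ such that:

- $\psi|_{A'}=f^{-1}$, $\ \ell\circ\psi\le\ell/\lambda$, and $\psi\phi=\mathrm{id}$;
- $\phi=f$ on $S\cap A$, and $\ell(\phi h)\le\lambda(\ell(h)+\delta)$ for $h\in S$.

*Proof.* For $w\in A_1\setminus B$, one of $w,wa_1,wa_2$ is hyperbolic with axis through $o$, since $a_1$ and $a_2$ fix no common arc. Add it to $S$. The minimal subtree of $H$ now contains $o$, and it lies in $X_{A_1}$. By (L) and (T2) we obtain $\pi:(T,\tilde o)\to(X,o)$.

Call a point of $T$ *marked* if it lies in $H\tilde o$ or in two components. Subdivide the arc components at their marked points.

*Step 1: old and new components.* Call a component *old* if it maps into one $A$-coset, and *new* otherwise. For $h\in S\cap A$, the segment $[\tilde o,h\tilde o]$ maps isometrically into $X_A$. By (∗∗), it runs only through old components.

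By (†) and (∗∗), no arc of a new indecomposable component maps into a piece. In particular such a component has trivial arc stabilizers. A new arc component also has trivial stabilizer, since otherwise it would map into a periodic line.

*Step 2: making the new components simplicial.* Let $Y$ be a new indecomposable component, with stabilizer $V$. As a vertex group of a finite graph of groups for $H$, the group $V$ is finitely generated relative to the stabilizers $V_y$ of marked points. Let $V=V_1*\dots*V_k*F_n$ be its Grushko decomposition relative to them.

We claim that each $V_i$ is elliptic in $Y$. If not, (T1) gives a non-degenerate subtree of $Y$ on which a subgroup of $V_i$ has dense orbits. If $V_i$ fixed a point $x\in X$, then $d(x,\pi(\cdot))$ would be constant on that subtree, which is impossible for a morphism. So $V_i$ is not elliptic in $X$. By (∗), its minimal subtree, which lies in $\pi(Y)$, contains an arc of a piece. Then some arc of $Y$ maps into that piece, contrary to Step 1.

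It follows that $V$ is non-abelian, and so acts irreducibly on $Y$. Take $\pi_j:Y_j\to Y$ from (T3). By (T4), choose equivariant approximations $y_j$ of the marked points $y$. If $V_y\ne1$, we may take for $y_j$ its unique fixed point, and then $\pi_jy_j=y$.

In all cases $\pi_jy_j\to y$. Indeed,
$$\limsup d(\pi_jy_j,v\pi_jy_j)\le d(y,vy)\qquad(v\in V),$$
and we apply this to two elements whose axes lie in different components of $Y\setminus\{y\}$.

Attach at $y_j$ a copy of the segment $[\pi_jy_j,y]$, and let its far end play the role of $y$. Replace $Y$ equivariantly by the resulting simplicial tree, and do the same for each orbit of new indecomposable components.

For large $j$ we obtain a pointed $H$-tree $(T',\tilde o)$ and an equivariant 1-Lipschitz map $\pi':(T',\tilde o)\to(X,o)$ with
$$d(\tilde o,h\tilde o)\le\ell(h)+\delta\qquad(h\in S).$$
The tree $T'$ consists of the old components and finitely many orbits of *free edges*. These have trivial stabilizers, and after subdivision they meet $H\tilde o$ and the rest of $T'$ only at their endpoints.

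*Step 3: defining $\phi$.* For each oriented free edge $e$, choose $x_e\in G$ such that $x_eo$ is the $\pi'$-image of the origin of $e$, with $x_{he}=hx_e$. Let $\bar e$ be the reversed edge. Then $p_e=x_e^{-1}x_{\bar e}$ depends only on the orbit of $e$, and $\ell(p_e)\le\operatorname{length}(e)$.

Lemma 7 gives $A''$, $\psi$ and elements $u_e$, depending only on the orbit, with
$$u_{\bar e}=u_e^{-1},\qquad\ell(u_e)=\lambda\operatorname{length}(e),\qquad\psi(u_e)=p_e.$$
If $[\tilde o,h\tilde o]$ crosses the free edges $e_1,\dots,e_n$ in order, put
$$\phi(h)=f(x_{e_1})\,u_{e_1}\,f(x_{\bar e_1}^{-1}x_{e_2})\,u_{e_2}\cdots u_{e_n}\,f(x_{\bar e_n}^{-1}h).$$
If $n=0$, put $\phi(h)=f(h)$. The arguments of $f$ lie in $A$, because a path through old components maps into one $A$-coset.

The formula respects concatenation of paths, and a backtrack $e\bar e$ cancels. So $\phi$ is a homomorphism. Applying $\psi$ makes the product telescope to $h$. Also $\ell(\phi h)\le\lambda d(\tilde o,h\tilde o)$. Finally, $n=0$ for $h\in S\cap A$, by Step 1. ∎

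**Lemma 9.** The map $f$ extends to a $\lambda$-map on $A_1$.

*Proof.* Write $A=P_{Y}$ and $A_1=P_{Y_1}$, with $Y\subset Y_1$ and $|Y_1|\le\mathfrak c$. Choose frames on $Y_1$, and let $w,v$ range over the indexed family $(w_{xy})$.

If $w\notin A$, then by (†) the arc $[o,wo]$ lies in no periodic line. So for each $v$, Lemma 1(b) gives a positive rational $\eta=\eta(w,v)<\ell(w)/2$ such that
$$E(w,v)=\{g\in G:\ \ell(g)\le\eta,\ \ \ell(v^{-1}gw)\le\eta\}$$
has at most one element $b$, and then both $b$ and $v^{-1}bw$ lie in $B$.

We seek elements $g'_y$, with $g'_o=1$, such that:

1. $\ell(w')=\lambda\ell(w)$ for all $w$, and $w'=f(w)$ when $w\in A$;
2. if $w\notin A$ and $b\in E(w,v)$, then $v'^{-1}bw'=v^{-1}bw$;
3. if $w\notin A$, then every $g\in M$ with $|g|\le\lambda\eta s$ and $|v'^{-1}gw'|\le\lambda\eta s$ lies in $E(w,v)$.

These conditions imply that $bwb'=v$ if and only if $bw'b'=v'$, for all $b,b'\in B$. This follows from 1 if $w,v\in A$, from 2 and 3 if $w\notin A$, and by symmetry if $v\notin A$. The Criterion then gives the required extension.

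There are at most $\mathfrak c$ first-order conditions, so it suffices to satisfy finitely many. Apply Lemma 8 to the finitely many elements $g_y$, $w$, $v$, $b$, $v^{-1}bw$ involved, and put $g'_y=\phi(g_y)$. Then
$$\lambda\ell(w)\le\ell(w')\le\lambda(\ell(w)+\delta).$$
So the given instances of 1 hold for small $\delta$. Those of 2 hold because $\phi$ fixes $S\cap B$.

For 3, let $g$ be as stated there. The segments $g[o,w'o]$ and $[o,v'o]$ have corresponding endpoints within $\lambda\eta$, and $\ell(w')>2\lambda\eta$. So they meet. As $A''$ is convex, it follows that $g\in A''$. Since $\ell\circ\psi\le\ell/\lambda$, the element $b=\psi(g)$ lies in $E(w,v)$.

Put $c=b^{-1}g\in\ker\psi$. By 2, it moves both $o$ and $w'o$ by at most $\lambda\eta$. If $c$ were hyperbolic, then $d(c^no,w'o)\le2\lambda\eta$ for some integer $n$. That would give
$$\ell(w)=\ell\bigl(\psi(c^{-n}w')\bigr)\le2\eta,$$
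contrary to the choice of $\eta$.

So $c$ fixes the midpoint of $[o,co]$, and is conjugate in $A''$ into $B$. Since $\psi$ is injective on $B$, we get $c=1$. Hence $g=b\in E(w,v)$. ∎

## 7. Proof of the Halving Theorem

Let $f$ be a $\lambda$-map on a small group, and let $g\in G$. We extend $f$ to a small group containing $g$.

The segment $[o,go]$ has countably many subarcs whose endpoints are at rational distance from $o$. For each one that lies in a piece, choose a full piece containing it (Lemma 4), and translate that piece to pass through $o$. Adjoin these pieces one at a time by Lemma 6, and take the union. This extends $f$ to a small group $A=P_Y$.

Put $A_1=P_{Y\cup[o,go]}$. By Lemma 2(a), a piece sharing an arc with $X_{A_1}$ shares an arc with a translate of $Y$ or of $[o,go]$. In either case it has an arc in an $A$-coset, so it lies in that coset by (∗∗). Thus (†) holds, and Lemma 9 extends $f$ to $A_1\ni g$.

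Apply this with $\lambda=\frac12$ to $f$, and with $\lambda=2$ to $f^{-1}$. It shows that the $\frac12$-maps between small convex subgroups form a back-and-forth system on $G$. Each of them therefore preserves all first-order formulas of the group $G$.

The identity of $B$ belongs to the system. Extend it to a map $f$ defined at $z$, and take $z'=f(z)$. ∎

This completes the proofs of Theorems 2 and 1.
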